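\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\str}{\operatorname{str}}

\begin{document}

\title[The conifold gap for free quotients]
{Holomorphic anomaly and the conifold gap for free quotients of Calabi-Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
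Let $X$ be the quotient of a Calabi-Yau complete intersection 3-fold in projective space by a free action of a finite group $G$. We prove finite generation, the holomorphic anomaly equation, and the conifold gap for the Gromov-Witten potentials of $X$, in all genera and for all discrete $B$-fields. The pole at the conifold point is a sum over irreducible projective representations of $G$. For the trivial $B$-field, it is the pole predicted by Gopakumar and Vafa. We also prove the genus 1 formula proposed in 1994 by Aspinwall and Morrison for the quotient of the quintic by $(\ZZ/5)^2$.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Fundamental groups}
Let $Y\subset\PP(V)$ be a nonsingular Calabi-Yau complete intersection 3-fold of degrees $d_1,\dots,d_r\geq 2$, and set
$$N=\dim V=r+4=\sum_j d_j\,,\qquad \mathsf d=\prod_j d_j\,.$$
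Let a finite group $G$ act freely on $Y$, and let
$$X=Y/G\,.$$
Examples are the quotients of the quintic by $\ZZ/5$ and $(\ZZ/5)^2$, and the quotient of an intersection of four quadrics by the quaternion group \cite{Be}.

Rational curves on $X$ lift to $Y$, so the two genus 0 theories agree up to the factor $|G|$. Curves of positive genus need not lift, and string theory makes two predictions about them.
\begin{enumerate}
\item[(i)] Aspinwall and Morrison \cite{AM} proposed a formula for the genus 1 invariants of the quintic modulo $(\ZZ/5)^2$.
\item[(ii)] Gopakumar and Vafa \cite{GV1,GV2} argued that a vanishing cycle with fundamental group $G$ carries one massless state for each irreducible representation $\rho$, of charge $\dim\rho$. Each state should contribute its own conifold pole in every genus.
\end{enumerate}
Prediction (ii), with the anomaly equations \cite{BCOV,YY} and the gap condition \cite{HKQ}, is the input for physics calculations on quotient 3-folds, see \cite{Mc}.

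For the quintic itself, the genus 1 formula is due to Zinger \cite{Zi}. Finite generation and the anomaly equations are due to Chang, Guo, and Li \cite{CGL1,CGL2}, with a second approach by Guo, Janda, and Ruan \cite{GJR}. Chang, Guo, You, and Zhang \cite{CGYZ} recently proved the gap for the quintic and three weighted hypersurfaces. All of these 3-folds are simply connected. We prove (i), and we prove (ii) for every $X=Y/G$.

\subsection{Invariants with $B$-fields}
Let $H\in H^2(X,\mathbb Q)$ pull back to the hyperplane class of $Y$, and let $\deg\beta=\int_\beta H\in\frac1{|G|}\ZZ$. By Hopf's sequence
$$0\to H_2(Y,\ZZ)\to H_2(X,\ZZ)\to H_2(G,\ZZ)\to 0\,,$$
a {\em $B$-field} $b\in H^2(G,\CC^*)$ defines a character of $H_2(X,\ZZ)$. For $g\geq1$, let
$$F^b_g(t)=\sum_{\beta}b(\beta)\,e^{t\deg\beta}\int_{[\overline M_g(X,\beta)]^{vir}}1\,.$$
In genus 1, the $\beta=0$ term is $-\frac t{24}\int_XHc_2$. As $b$ varies, these series determine the invariant of each integral class $\beta$.

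Let $\Irr(G,b)$ be the set of irreducible modules over the group algebra of $G$ twisted by $b$, the irreducible projective representations with multiplier $b$.

\subsection{Holomorphic anomaly}
Let
$$\mu=\prod_jd_j^{d_j}\,,\quad x=\mu q\,,\quad \delta=1-x\,,\quad w=-\frac x\delta\,,\quad \DD=q\frac d{dq}\,.$$
Let $\alpha_1,\dots,\alpha_4$ be the fractions $k/d_j$ with $0<k<d_j$, and let $s$ be their third elementary symmetric function. The Picard-Fuchs operator
\begin{equation}\label{PF}
\DD^4-x\prod_{i=1}^4(\DD+\alpha_i)
\end{equation}
has solutions $I_0=1+O(q)$ and $I_1=I_0\log q+O(q)$. We substitute $t=I_1/I_0$ and define
$$A=\frac{\DD^2t}{\DD t}\,,\qquad B_k=\frac{\DD^kI_0}{I_0}\,,\qquad
P^b_{g,n}=I_0^{2-2g}(\DD t)^n\,\frac{d^nF^b_g}{dt^n}\,.$$
The series $A,B_1,B_2,B_3$ are algebraically independent over
$$\LL=\CC[q^{1/|G|},\delta^{-1}]$$
by Lemma \ref{periods} below. Three combinations play a special role:
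$$E_1=A+2B_1\,,\quad E_2=B_2-B_1E_1\,,\quad E_3=B_3+B_1\big(E_2+w(E_1+s)\big)\,.$$

\begin{Thm}\label{HAE}
For every $B$-field $b$,
\begin{enumerate}
\item[(i)] $P^b_{1,1}+\frac12A+\big(2-\frac1{24}\int_Xc_3\big)B_1\in\LL$,
\item[(ii)] $P^b_{g,0}\in\LL[E_1,E_2,E_3]$ for $g\geq2$,
\item[(iii)] for $g\geq 2$, the following equation holds in $\LL[A,B_1,B_2,B_3]$:
$$-\frac{\mathsf d}{|G|\,\delta}\,\frac{\partial P^b_{g,0}}{\partial A}
=\frac12P^b_{g-1,2}+\frac12\sum_{h=1}^{g-1}P^b_{h,1}P^b_{g-h,1}\,.$$
\end{enumerate}
\end{Thm}

\subsection{The conifold gap}
Let $\cO$ be the ring of holomorphic germs at $x=1$. Fractional powers of $q$ are taken to be positive at that point. A {\em conifold frame} is a pair of solutions of \eqref{PF} in $\cO$,
$$\omega_0=1+O(\delta)\,,\qquad\omega_1=\delta+O(\delta^2)\,,$$
for which $\omega_1\log\delta+\cO$ also contains a solution. Let $t_c=\omega_1/\omega_0$. By Theorem \ref{HAE}, the series $\frac{dF_1^b}{dt}$ and $F^b_{g}$, $g\geq 2$, are differential expressions in $I_0$ and $I_1$. Replacing $I_k$ by $\omega_k$ defines the conifold series $\frac{dF_1^{b,c}}{dt_c}$ and $F_g^{b,c}$. We write $\BB_k$ for Bernoulli numbers and polynomials.

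\begin{Thm}\label{gap}
For every $B$-field $b$, every conifold frame, and $g\geq2$,
$$F_g^{b,c}\equiv\frac{(-1)^{g-1}\BB_{2g}}{2g(2g-2)\,\mathsf d^{\,g-1}}
\sum_{\rho\in\Irr(G,b)}\left(\frac{\dim\rho}{|G|}\,t_c\right)^{2-2g}\mod\cO\,.$$
In genus 1,
$$\frac{dF_1^{b,c}}{dt_c}\equiv-\frac{|\Irr(G,b)|}{12\,t_c}\mod\cO\,.$$
\end{Thm}

For the quaternion group and $b=1$, the sum of $(\dim\rho)^{2-2g}$ is $4+2^{2-2g}$. For $(\ZZ/5)^2$, the sum is $25$ if $b=1$ and $5^{2-2g}$ otherwise.

\subsection{Constants}\label{const}
The character $\beta\mapsto e^{2\pi i\deg\beta}$ is a $B$-field $b_0$. Replacing $b$ by $bb_0$ changes the branch of $q^{1/|G|}$, so Theorem \ref{gap} gives the poles at all points over $x=1$. Theorems \ref{HAE} and \ref{gap} therefore determine $P^b_{g,0}$ from lower genus up to a polynomial in $q^{1/|G|}$. We do not determine the polynomial in general, but we do so in genus 1 for quintics.

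\begin{Thm}\label{gone}
Let $Y$ be a quintic and $b=1$. For $G=\ZZ/5$,
$$F_1=-\tfrac{11}3\log I_0-\tfrac12\log\DD t-\tfrac5{12}\log(q\delta)\,.$$
For $G=(\ZZ/5)^2$,
$$F_1=-\tfrac73\log I_0-\tfrac12\log\DD t-\tfrac1{12}\log(q\delta)-2\log(1-5q^{1/5})\,.$$
\end{Thm}

The second formula is the prediction of \cite[Section 4]{AM}, where the potential is normalized to be $2F_1$. It yields the virtual counts $10,10,70,280,888,\dots$ of elliptic curves listed there.

\subsection{Method}
We study a nonsingular orbifold $\cW$ with a $\CC^*$-action whose fixed loci are a gerbe over $X$ and the classifying stack of a central extension of $G$. The representations in Theorem \ref{gap} come from the second locus. The $B$-fields are separated by computing the $R$-matrix of $\cW$ in every twisted sector.

The orbifold $\cW$ is built from a smoothing of the projective cone over $Y$. For the quintic, curves in the cone are counted by mixed spin fields in \cite{CGL1,CGYZ}. Localization on the related degeneration to the normal cone appears in \cite{FL}. We use only ordinary orbifold Gromov-Witten theory. The idea of transferring the gap from the vertex of the cone by a factorization of the $R$-matrix is due to \cite{CGYZ}. We also use their theorem for the quintic to evaluate one universal constant in each genus.

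\section{Periods}

Let $\mathbb F$ be the differential field generated by $I_0$, $I_1$, and the rational powers of $q$. Let $\cO'=\cO[\delta^{-1}]$.

\begin{Lemma}\label{periods}
The series $A,B_1,B_2,B_3$ are algebraically independent over $\CC(q)$, and the ring $\CC[w,A,B_1,B_2,B_3]$ is closed under $\DD$. Conifold frames exist. For each, $I_k\mapsto\omega_k$ defines an embedding of differential fields $\mathbb F\to\cO'$.
\end{Lemma}

\begin{proof}
The $\alpha_i$ are symmetric about $\frac12$, so
$$\textstyle\prod_i(\DD+\alpha_i)=\DD^4+2\DD^3+(s+1)\DD^2+s\DD+\prod_i\alpha_i\,.$$
For solutions $\omega,\omega'$, let $\mathsf w_{ij}=\DD^i\omega\,\DD^j\omega'-\DD^j\omega\,\DD^i\omega'$. Differentiation shows that
$$\{\omega,\omega'\}=\delta(\mathsf w_{03}-\mathsf w_{12})-x\,\mathsf w_{02}-sx\,\mathsf w_{01}$$
is constant. It is a symplectic form on the space of solutions, and $\{I_0,I_1\}=0$ by evaluation at $q=0$. Hence, for $\omega=I_0,I_1$,
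\begin{equation}\label{plane}
\DD^2\omega=E_1\DD\omega+E_2\omega\,,\qquad \DD^3\omega=E'\DD\omega+E_3\omega\,,
\end{equation}
where $E'=-E_2-w(E_1+s)$. We obtain $\DD E_1=E'-E_1^2-E_2$. With \eqref{PF} and $\DD w=w(1-w)$, closure under $\DD$ follows.

The differential Galois group of \eqref{PF} is $\mathrm{Sp}_4$ by \cite[Theorem 6.5]{BH}. It is connected, so it is unchanged by adjoining roots of $q$. The stabilizer of $A,B_1,B_2,B_3$ is the Borel subgroup of the flag $\langle I_0\rangle\subset\langle I_0,I_1\rangle$. Its codimension is 4, which proves independence.

At $x=1$, the exponents are $0,1,1,2$ and there are three independent holomorphic solutions \cite[Section 2]{BH}. So conifold frames exist, and $\omega_1$ spans the image of the local monodromy minus the identity. Since $\omega_0$ is invariant, $\{\omega_0,\omega_1\}=0$. The group $\mathrm{Sp}_4$ is transitive on pairs of independent orthogonal vectors. The embedding is thus analytic continuation along $0<x<1$ followed by a Galois automorphism.
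\end{proof}

\section{Localization}

\subsection{The master space}
Fix a finite central extension
$$1\to K\to\Gamma\to G\to1$$
and a lift of the action on $\PP(V)$ to a linear action of $\Gamma$ on $V$. Each character $\chi$ of $K$ defines a $B$-field, and we write $P^\chi_{g,n}$ for the associated series. For Theorems \ref{HAE} and \ref{gap}, we take a Schur cover, for which the lift exists and every $B$-field occurs.

Write the equations of $Y$ as a $\Gamma$-equivariant polynomial map $\mathsf f:V\to U$, where $\dim U=r$. Define
$$W=\big\{([\mathsf v:\mathsf u],\mathsf y)\in\PP(V\oplus\CC)\times U\ \big|\ \mathsf f_j(\mathsf v)=\mathsf y_j\mathsf u^{d_j}\big\}\,,\qquad\cW=[W/\Gamma]\,.$$
The chart $\mathsf u\neq0$ is isomorphic to $V$, and $d\mathsf f$ has rank $r$ along $\mathsf u=0$. Hence $W$ is nonsingular of dimension $N$, and $c_1(W)$ is the hyperplane class.

Let $\CC^*$ act with weight $1$ on $\mathsf u$ and weight $-d_j$ on $\mathsf y_j$. We set the equivariant parameter to 1. The fixed locus is
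$$\cZ=\cX\sqcup B\Gamma\,,\qquad\cX=[Y/\Gamma]\,.$$
Lift $H$ to the equivariant hyperplane class which restricts to $H$ on $\cX$ and to $-1$ on $B\Gamma$. The normal bundle of $\cX$ has Chern roots $1+H,-d_1,\dots,-d_r$. The normal bundle of $B\Gamma$ is $V$ with weight $-1$.

The localized Chen-Ruan cohomology of $\cW$ is $\cH=H^*_{CR}(\cZ)$, with unit $\one$ and pairing $\eta_\cW$. The sectors of $\cX$ have fundamental classes $1_a$ for $a\in K$. Those of $B\Gamma$ have fundamental classes $o_\gamma$, indexed by the conjugacy classes of $\Gamma$.

\subsection{Graph sums}
A {\em theory} $\Omega$ is a collection of supersymmetric multilinear forms $\Omega_{g,n}$ on $\cH[[z]]$, for $2g-2+n>0$, which vanish when the total power of $z$ exceeds $3g-3+n$. Our examples are ancestor correlators, with the convention that {\em $z$ is inserted as $-\psi$}.

Let $\VV\in\cH^{\otimes2}[[z,z']]$ be supersymmetric and $\TT\in z\cH[[z]]$. Define $(\VV,\TT)\cdot\Omega$ as the sum over stable graphs, weighted by automorphisms, with $\VV$ on the edges and
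$$\sum_{k\geq0}\frac1{k!}\,\Omega_{h,n+k}(\,\cdots,\TT,\dots,\TT)$$
at the vertices. Edge and tail insertions commute, so
\begin{equation}\label{add}
(\VV',\TT')\cdot(\VV,\TT)\cdot\Omega=(\VV+\VV',\TT+\TT')\cdot\Omega
\end{equation}
whenever the sums converge formally. The graphs which occur only on the left have a genus 0 vertex stabilized by tails, and vanish because $z$ divides the tails.

Let $\Omega^\cW$ be the equivariant ancestor theory of $\cW$, with degree $k$ weighted by $q^k$.

\begin{Lemma}\label{poly}
Every correlator of $\Omega^\cW$ is a polynomial in $q^{1/|\Gamma|}$.
\end{Lemma}

\begin{proof}
We may assume the insertions are non-localized homogeneous classes. The moduli space of degree $k$ maps is proper over $U/\Gamma$, and its virtual dimension is $k$ plus a constant. The correlator depends only on the push-forward of the integrand to the equivariant Borel-Moore homology of $U/\Gamma$. The push-forward vanishes once its dimension exceeds $r$.
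\end{proof}

\subsection{The fixed locus}\label{fixed}
For an even class $\tau$ in the untwisted sector, let $\Omega_\tau$ be the ancestor theory of $\cZ$ at $\tau$. On each component, we multiply the genus $g$ part by the $(g-1)$-st power of the product of the normal weights. Let $\eta$ be the correspondingly rescaled pairing. Set
$$1_\chi=\frac1{|K|}\sum_{a\in K}\chi(a)^{-1}1_a\,,\qquad
o_\chi=\frac1{|K|}\sum_{a\in K}\chi(a)^{-1}o_a\,.$$
By the calculations for banded gerbes \cite{AJT} and for $B\Gamma$ \cite{JK}, $\Omega_\tau$ is a direct sum of the following theories.
\begin{enumerate}
\item[$\bullet$] For each $\chi$, the theory of $X$ with $B$-field $\chi$ on $H^*(X)1_\chi$, multiplied by $\mathsf c^{\,g-1}$, where $\mathsf c=(-1)^r\mathsf d\,|K|^2$.
\item[$\bullet$] For each irreducible representation $\rho$ of $\Gamma$, the theory of a point multiplied by $(-1)^{N(g-1)}(\dim\rho/|\Gamma|)^{2-2g}$.
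\end{enumerate}
The class $o_\chi$ is the sum of the units of the summands $\rho$ on which $K$ acts by $\chi$. These $\rho$ form $\Irr(G,\chi)$. The opposite sign convention for multipliers replaces $\rho$ by its dual and does not affect our statements.

Write the Chern roots of the normal bundle on a sector of $\cZ$ as $\lambda=\lambda_0+h$, with $\lambda_0$ the weight, and let $\mathsf a\in[0,1)$ be the age of the root. Define
$$\Delta=\prod_\lambda\lambda^{\mathsf a}\Big(\frac{\lambda}{\lambda_0}\Big)^{-\frac12}
\exp\Big(\frac{h-\lambda\log(\lambda/\lambda_0)}z-\sum_{k\geq1}\frac{\BB_{k+1}(\mathsf a)}{k(k+1)}\frac{z^k}{\lambda^k}\Big)\,.$$
Negative weights are given argument $\pi$.

\subsection{The localization formula}
For a Gromov-Witten theory with dual bases $\varphi_i,\varphi^i$, the fundamental solution is
$$S(z)v=v+\sum_i\Big\langle\!\!\Big\langle\frac{\varphi_i}{z-\psi},v\Big\rangle\!\!\Big\rangle_{0,2}\varphi^i\,.$$
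It is an isometry for the pairing $(u(-z),v(z))$. Let $S_\tau$ be the solution of $\cZ$ at $\tau$, and $S^\cW$ the solution of $\cW$ at 0. The $q$-coefficients of $S^\cW$ are rational in $z$, and we expand them at $z=0$.

\begin{Prop}\label{loc}
There is an even untwisted class $\tau$ for which the isometry
$$R=S_\tau^{-1}\Delta\,S^\cW$$
has no negative powers of $z$. Moreover,
$$\Omega^\cW(v_1,\dots,v_n)=\Big(\big(\VV,z(R\one-\one)\big)\cdot\Omega_\tau\Big)(Rv_1,\dots,Rv_n)\,,$$
where
$$\VV=\frac{(R(z)\otimes R(z'))\,\eta_\cW^{-1}-\eta^{-1}}{z+z'}\,.$$
\end{Prop}

\begin{proof}
The argument is Givental's \cite{Gi}, as extended to fixed loci of positive dimension in \cite{CGT,CGL1}. We first use the theory of $\cZ$ twisted by the inverse Euler class of the normal bundle, whose pairing is $\eta_\cW$.

Apply virtual localization \cite{GP}. A component of a fixed stable map is {\em moving} if it does not map to $\cZ$. Moving components are rational with at most two special points, so they are contracted by stabilization. Remove from the domain those connected components of the preimage of $\cZ$ which survive stabilization. What remains are rational trees attached along moving components: unmarked tails, legs with one marking, and bridges.

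Let $\epsilon(z)$, $L(z)v-v$, and $\VV_0(z,z')$ be the contributions to
$$\Big\langle\frac{\varphi_i}{z-\psi}\Big\rangle\varphi^i\,,\quad
\Big\langle\frac{\varphi_i}{z-\psi},v\Big\rangle\varphi^i\,,\quad
\Big\langle\frac{\varphi_i}{z-\psi},\frac{\varphi_j}{z'-\psi}\Big\rangle\varphi^i\otimes\varphi^j$$
in genus 0 of the fixed loci whose descendent markings lie on moving components. They are regular at $z=z'=0$ and vanish at $q=0$. Smoothing an attaching node contributes $(-\psi-\psi')^{-1}$. Hence $\Omega^\cW$ is a stable graph sum of twisted {\em descendent} correlators of $\cZ$, with tails $\epsilon$, legs $L$, and edges $\VV_0$.

We use two standard facts, see \cite[Appendix 2]{CG}. First, the genus 0 two-point correlators at $\epsilon$ equal those at a primary point $\tau$. The point is even and untwisted because $\epsilon$ is. Let $S$ be the twisted solution at $\tau$, and let $\bar f=[S^{-1}f]_+$, where $[\ ]_+$ removes negative powers of $z$. Then
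\begin{equation}\label{two}
f+\Big\langle\!\!\Big\langle\frac{\varphi_i}{z-\psi},f\Big\rangle\!\!\Big\rangle\varphi^i=S\bar f\,.
\end{equation}
Second, a descendent insertion $f$ at $\tau$ equals the ancestor insertion $\bar f$. So $\Omega^\cW$ is a graph sum of ancestors at $\tau$, with tails $\overline{\epsilon-\tau}$, legs $\bar L$, and edges $\bar\VV_0$.

Localization of $S^\cW$ and \eqref{two} give $S^\cW=S\bar L$. By WDVV, the correlator with two descendent markings is $((S\otimes S)\eta_\cW^{-1}-\eta_\cW^{-1})/(z+z')$ for $\cZ$, and similarly for $\cW$. Its localization gives
$$\frac{(S^\cW\otimes S^\cW)\eta_\cW^{-1}}{z+z'}=\frac{(S\otimes S)\eta_\cW^{-1}}{z+z'}+(S\otimes S)\bar\VV_0\,.$$
The string equation gives $z\one+\epsilon=[zS^\cW\one]_+$ and $z\one+\tau=[zS\one]_+$, so $\overline{\epsilon-\tau}=z(\bar L\one-\one)$. The Proposition therefore holds for the twisted theory, with $\bar L$ in place of $R$.

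By quantum Riemann-Roch \cite{CG,Ts}, the quantization of $\Delta$ carries the twisted descendent potential to a multiple of the untwisted one, rescaled as in Section \ref{fixed}. In ancestor form, the statement is that $S_{\tilde\tau}^{-1}\Delta S$ is regular in $z$ for some $\tilde\tau$, and that the two ancestor theories are related by the graph sum of this operator. The unpointed correlators are fixed by the dilaton equation. We compose the two graph sums by \eqref{add}.
\end{proof}

\section{The $R$-matrix}

\subsection{Overview}
A $\Gamma$-cover of a 2-pointed genus 0 curve has inverse monodromies at the markings. Hence $S^\cW$, $S_\tau$, and $R$ preserve the decomposition
$$\cH=\cH'\oplus\bigoplus_{a\in K}\cH_a\,,\qquad\cH_a=H^{even}(X)1_a\oplus\CC o_a\,,$$
where $\cH'$ is spanned by the odd classes and the $o_\gamma$ with $\gamma\notin K$. On $\cH_a$, these operators are the same for $[W/\Gamma]$ as for $[W/K]$, since the relevant curves lift to $[W/K]$. We calculate $R$ on each summand.

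Let $\mu_0=\prod_jd_j!$, and define $\nabla=z\DD+H*+\mu_0q$ using the quantum product of $\cW$. The operator $e^{\mu_0q/z}q^{H/z}S^\cW$ intertwines $\nabla$ with $z\DD$.

\subsection{Hypergeometric series}
Let $a\in K$ act on $V$ by $e^{-2\pi i\theta}$ with $0\leq\theta<1$. The ages of the normal directions are $\theta,\langle-d_1\theta\rangle,\dots,\langle-d_r\theta\rangle$ on $1_a$ and $\langle-\theta\rangle$ on $o_a$. Let $[\lambda]_n$ be the product of $\lambda+kz$ over all $0<k\leq n$ with $k\equiv n$ mod $\ZZ$. Define
$$c_n=\frac{\prod_j[d_jH]_{d_jn}}{[H]_n^N\,[H+1]_{n-\theta}}\,,\qquad
J_a=\sum_{n\in\ZZ_{\geq0}}q^nc_n1_a+\sum_{n\in\theta+\ZZ_{\geq0}}q^nc_no_a\,.$$
All terms are regular at $z=\infty$. The value $\sigma_a=J_a|_{z=\infty}$ lies in $1_a+\CC q^\theta o_a$, and $\sigma_1=\one$. Below, $c_\theta$ denotes the value at $H=-1$.

\begin{Lemma}\label{mirror}
We have $J_a=e^{\mu_0q/z}S^\cW\sigma_a$. The vectors $\nabla^k\sigma_a$, $0\leq k\leq4$, form a basis of $\cH_a$ over $\CC[q^{\pm1/|\Gamma|}][[z]]$.
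\end{Lemma}

\begin{proof}
The stack $[W/K]$ is cut out of the toric stack $[(\PP(V\oplus\CC)\times U)/K]$ by line bundles of classes $d_jH$. By \cite[Section 4]{CCIT}, the extended twisted $I$-function of a semi-projective toric stack lies on the Lagrangian cone of the Euler-twisted theory. Extend by one variable, attached to the sector of $a$ containing $\PP(V)$. The terms of order 0 and 1 in that variable are $J_1$ and $J_a$, with $d_jH$ shifted by an auxiliary fiber weight. Since $J_1=\one+\mu_0q\one/z+O(z^{-2})$, the vector $J_a$ is tangent to the cone at the parameter $\mu_0q\one$. A tangent vector is determined by its regular part at $z=\infty$, here $\sigma_a$. The first claim thus holds in the twisted theory.

The line bundles need not be convex, but they have no $H^1$ on 2-pointed genus 0 curves, compare \cite{HS}. Indeed, let $\mathcal L$ have non-negative degree on each component of such a curve $C$. A nonzero section of $\omega_C\otimes\mathcal L^{-1}$ restricts, on a connected component $C'$ of its support, to a section of $\omega_{C'}\otimes\mathcal L^{-1}$ with finitely many zeros. All stacky nodes of $C$ lie on the chain between the markings. So $C'$ has at most two stacky nonsingular points and $\deg\omega_{C'}<0$, a contradiction. By functoriality of the virtual class \cite{KKP}, we may set the fiber weight to 0 and restrict to $[W/K]$.

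By the recursion for $c_n$, the series $q^{H/z}J_a$ is annihilated by
\begin{equation}\label{ODE}
(z\DD)^4(z\DD+1-\theta z)-x\prod_i(z\DD+\alpha_iz)\,.
\end{equation}
Abel's formula for the Wronskian gives
$$z\DD\log\det(\nabla^k\sigma_a)=\theta z+x-1-\operatorname{tr}(H*+\mu_0q)\,.$$
The determinant is polynomial in $z$, so the terms without $z$ cancel. Comparing lowest terms in $q$, we find that it equals $c_\theta\,(\theta z-1)^4q^\theta$, which is a unit.
\end{proof}

\subsection{The rows of $X$}
Let
$$e_0=I_0\,,\quad e_1=I_0\,\DD t\,H\,,\quad e_2=\frac{H^2}{\delta I_0\,\DD t}\,,\quad e_3=\frac{H^3}{\delta I_0}\,.$$
Let $\nabla^X=z\DD+(\DD t)H*$ be the quantum connection of $X$, and let $\mathbb S=q^{H/z}S_{(t-\log q)H}$ be its solution. The mirror theorem for $Y$ and the resulting Yukawa coupling \cite{Gi0,CK} state
\begin{equation}\label{conn}
\mathbb Se_0=q^{H/z}\sum_{n\geq0}q^n\frac{\prod_j[d_jH]_{d_jn}}{[H]_n^N}\,,\qquad
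\nabla^Xe_k=e_{k+1}+z\nu_ke_k\,,
\end{equation}
where $e_4=0$ and $(\nu_k)=(B_1,\,A+B_1,\,-w-A-B_1,\,-w-B_1)$. For any polynomial $Q$, it follows that
\begin{equation}\label{modH}
Q(\nabla^X/z)e_0\equiv Q(\DD)I_0+\frac{Q(\DD)I_1-t\,Q(\DD)I_0}z\,H\mod H^2\,.
\end{equation}

Define a power series in $z$ with coefficients in $\CC[n]$ by
$$\phi_\theta(n)=\exp\sum_{k\geq1}\frac{(-z)^k}{k(k+1)}\big(\BB_{k+1}(n+1-\theta)-\BB_{k+1}(1-\theta)\big)\,.$$
Let $\Delta_a(z)$ be the value of $\Delta$ on $1_a$ at $H=0$. The difference and addition formulas for Bernoulli polynomials give
$$\frac{\phi_\theta(H/z+n)}{\phi_\theta(H/z)}=\frac1{[H+1]_{n-\theta}}\,,\qquad
\Delta1_a=\Delta_a\,\phi_\theta(H/z)1_a\,.$$
Hence, omitting $1_a$ from the notation,
\begin{equation}\label{lap}
\Delta\,q^{H/z}J_a\big|_\cX=\Delta_a\,\phi_\theta(\DD)\,\mathbb Se_0=\Delta_a\,\mathbb S\,\phi_\theta(\nabla^X/z)e_0\,.
\end{equation}

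The $z^j$-coefficient of $\phi_\theta$ has degree at most $2j$. By \eqref{conn}, the only pole of $\phi_0(\nabla^X/z)e_0$ in $z$ is simple and lies along $e_2,e_3$. Cup product with $e_2/I_0$ sends $e_0,e_1$ to $e_2,e_3$. So there is a class
$$\tau'=(h_2e_2+h_3e_3)/I_0\,,\qquad h_k\in\CC[w,A,B_1,B_2,B_3]\,,$$
for which $e^{-\tau'/z}\phi_0(\nabla^X/z)e_0$ is regular. Shifting by a class in $H^0(X)\oplus H^{\geq4}(X)$ multiplies the solution of $X$ by the corresponding exponential and leaves the ancestor theory unchanged. We conclude from \eqref{lap} for $a=1$ that
$$\tau|_\cX=-\mu_0q+(t-\log q)H+\tau'\,.$$
Indeed, any other value would give $R\one$ a pole, at the first order in $q$ where the two values differ. Therefore,
\begin{equation}\label{Xrow}
R\,\nabla^k\sigma_a\big|_\cX=\Delta_a\,e^{-\tau'/z}\,(\nabla^X)^k\,\phi_\theta(\nabla^X/z)\,e_0\,.
\end{equation}

For $v$ in $\cH_a$, let $\ell_0(v)$, $\ell_1(v)$, and $\ell(v)$ be the coefficients of $1_a$, $H1_a$, and $o_a$ in $Rv$. By \eqref{Xrow},
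\begin{equation}\label{int01}
\ell_0\nabla=z\DD\,\ell_0\,,\qquad\ell_1\nabla=z\DD\,\ell_1+(\DD t)\ell_0\,.
\end{equation}

\subsection{The row of the vertex}
The following polynomiality is of the type found by Zagier and Zinger \cite{ZZ}. Let $\Delta^o_a(z)$ be the value of $\Delta$ on $o_a$.

\begin{Lemma}\label{vertex}
We have $\ell\,\nabla=(z\DD+x-1)\ell$ and
$$\ell(\sigma_a)=\Delta^o_a\,c_\theta\,q^\theta\delta^{-2}\,\mathsf g\,,$$
where $\mathsf g=1+z\big(3w^2-(2\theta+3+s)w\big)+\cdots\in\CC[w][[z]]$.
\end{Lemma}

\begin{proof}
On $B\Gamma$, $S_\tau$ is the scalar $e^{\tau/z}$. So $\ell\,\nabla=M\ell$, where $M=z\DD+p$ for a series $p=-1+O(q)$. The series $\ell(\sigma_a)$ is annihilated by \eqref{ODE} with $z\DD$ replaced by $M$. Setting $z=0$ gives $p=x-1$. Since $Mx=x(M+z)$, the equation becomes
$$\Big(M^4(\DD-\theta)+x\,\frac{(M+z)^4-\prod_i(M+\alpha_iz)}z\Big)\,x^\theta p^{-2}\mathsf g=0\,.$$
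We have $x/p=w$ and $1/p=w-1$. Also
$$M\circ x^\theta p^j=x^\theta p^{j+1}M_j\,,\qquad M_j=1+z(w-1)(\DD+\theta+jw)\,.$$
After division by $x^\theta p^2$, the operator acting on $\mathsf g$ is
$$M_1M_0M_{-1}M_{-2}(\DD-2w)+w\big(2M_0M_{-1}M_{-2}+(5-s)z(w-1)M_{-1}M_{-2}+\cdots\big)\,,$$
where the omitted terms are divisible by $z^2(w-1)^2$. As $\DD=w(1-w)\frac d{dw}$, the operator is left divisible by both $w$ and $1-w$. The quotient is $\frac d{dw}+z\,\mathcal D$ for an operator $\mathcal D$ preserving $\CC[w][[z]]$. We solve order by order in $z$ with $\mathsf g=1$ at $w=0$. The first step gives the derivative $6w-(2\theta+3+s)$.
\end{proof}

\subsection{The remaining sectors}
Let
$$\LL'=\CC[q^{\pm1/|\Gamma|},\delta^{-1}]\,,\qquad\mathsf G=\LL'[A,B_1,B_2,B_3]\,.$$
On the target of $R$, we call {\em adapted} the basis formed by the $e_k1_a$, the $o_\gamma$, and constant odd classes.

\begin{Prop}\label{ring}
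On $\cH'$, we have $R=\Delta$. The operator $H*+\mu_0q$ vanishes on odd classes. With the adapted basis on the target and a constant basis on the source, $R$ and $R^{-1}$ have entries in $\mathsf G[[z]]$.
\end{Prop}

\begin{proof}
On odd classes $R\nabla=z\DD R$, and on the $o_\gamma$ with $\gamma\notin K$ we have $R\nabla=(z\DD+x-1)R$. Setting $z=0$ shows that $H*+\mu_0q$ is the scalar $0$ or $x-1$ respectively. Then $R$ is independent of $q$ and equals its value $\Delta$ at $q=0$. On $\cH_a$, we use \eqref{Xrow} and Lemmas \ref{periods}, \ref{mirror}, and \ref{vertex}. Finally, $R^{-1}$ is the adjoint of $R(-z)$, and $\eta$ has entries in $\LL'$ in the adapted basis.
\end{proof}

\section{Holomorphic anomaly for free quotients}

\subsection{Weights}\label{weights}
Let $\mathbf u=e_01_1+\delta^{-2}o_1$. Define $\Theta$ by multiplying $(\Omega_\tau)_{g,n}$ by $I_0^{-(2g-2+n)}$ on $\cX$ and by $\delta^{2(2g-2+n)}$ on $B\Gamma$. Then $\Theta$ satisfies the string and dilaton equations with unit $\mathbf u$. By the dilaton equation, Proposition \ref{loc} becomes
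\begin{equation}\label{main}
\Omega^\cW=\big((\VV,\TT)\cdot\Theta\big)\circ R\,,\qquad\TT=z(R\one-\mathbf u)\,.
\end{equation}
On the summand $H^*(X)1_\chi$,
$$\Theta_{g,n}(e_1,\dots,e_1)=\mathsf c^{\,g-1}P^\chi_{g,n}\,,$$
$$\Theta_{0,3}(e_1,e_1,e_1)=\Theta_{0,3}(e_0,e_1,e_2)=\eta(e_k,e_{3-k})=\frac{\mathsf d}{\mathsf c\,|G|\,\delta}\,.$$

Give $z^k\gamma$, for $\gamma\in H^j(X)1_a$, the {\em weight} $k+\frac j2$. By the dimension constraint, an $n$-point correlator of $\Theta$ on $\cX$ vanishes unless its total weight is $n$. The tail $\TT$ has weight at least 2 on $\cX$ and is divisible by $z^2$ on $B\Gamma$. So the sums in \eqref{main} are finite.

Let $\Theta'=(0,\TT)\cdot\Theta$. On $\cX$, an $n$-point correlator of $\Theta'$ vanishes if the total weight exceeds $n$, and agrees with $\Theta$ if the total weight is $n$. By \eqref{add},
\begin{equation}\label{inv}
\Theta'=\Big(\Big(\frac{(R^{-1}\otimes R^{-1})\eta^{-1}-\eta_\cW^{-1}}{z+z'},\,0\Big)\cdot\Omega^\cW\Big)\circ R^{-1}\,.
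\end{equation}
Lemma \ref{poly} and Proposition \ref{ring} now show that all correlators of $\Theta$ in the adapted basis lie in $\mathsf G$.

\subsection{Proof of Theorem \ref{HAE}}
We differentiate \eqref{inv} one edge at a time. This way of obtaining anomaly equations is due to Lho and Pandharipande \cite{LP}, who credit Guo for the case in which the cut edge carries $1\otimes H^2$.

The elements $B_1,E_1,E_2,E_3$ freely generate $\mathsf G$ over $\LL'$. Let $\partial_B$ be the derivative in $B_1$ with the $E_k$ fixed, and $\partial_A$ the derivative in $A$ with the $B_k$ fixed. On $\LL'[E_1,E_2,E_3]$,
\begin{equation}\label{dA}
\partial_A=\frac\partial{\partial E_1}-B_1\frac\partial{\partial E_2}-B_1(B_1-w)\frac\partial{\partial E_3}\,.
\end{equation}
Let $f_k=(\nabla^X)^ke_0$. By \eqref{plane}, \eqref{conn}, and \eqref{modH},
\begin{gather*}
e_1=f_1-zB_1f_0\,,\qquad e_2=f_2-zE_1f_1-z^2E_2f_0\,,\\
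e_3=f_3-z^2E'f_1-z^3E_3f_0-z(B_1-w)e_2\,.
\end{gather*}

By \eqref{PF}, the vector $(\nabla^X)^k\phi_\theta(\nabla^X/z)e_0$ has coefficients in $\LL'((z))$ in the basis $f_0,\dots,f_3$. So $R$ depends on the generators only through the above change of basis, which preserves weight, and through $\tau'/z$, which raises weight. For $\partial=\partial_A$ or $\partial_B$, we therefore have $\partial(R^{-1})=R^{-1}\Lambda$. Here $\Lambda$ is regular in $z$, acts in the same way on every $H^{even}(X)1_a$, kills the other adapted basis vectors, and does not lower weight. Its weight-preserving part is found by differentiating the formulas for $e_k$:
$$\partial_A:\ e_2\mapsto-ze_1\,,\qquad\quad\partial_B:\ e_1\mapsto-ze_0\,,\ \ e_3\mapsto-ze_2\,,$$
with the other $e_k$ sent to 0.

By the Leibniz rule and Lemma \ref{poly}, the derivative of a correlator of $\Theta'$ is a sum of two kinds of terms. Either $\Lambda$ is applied to an insertion, or an edge is cut and
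$$\frac12\cdot\frac{(\Lambda(z)\otimes1+1\otimes\Lambda(z'))\,\eta^{-1}}{z+z'}$$
is inserted at the two new markings. When the total weight is $n$, only the weight-preserving part of $\Lambda$ contributes, and $\Theta'$ can be replaced by $\Theta$ throughout. On the summand $\chi$, the cut edge then carries $-\mathsf c|G|\delta/2\mathsf d$ times
$$e_1\otimes e_1\ \ \text{for }\partial_A\,,\qquad e_0\otimes e_2+e_2\otimes e_0\ \ \text{for }\partial_B\,.$$

For $g\geq2$, the formula for $\partial_A$ is equation (iii). We have $\Theta_{h,1}(e_0)=0$ by weight, and $\Theta_{g-1,2}(e_0,e_2)=0$ by the string equation. Hence $\partial_BP^\chi_{g,0}=0$, and (ii) holds over $\LL'$. In genus 1, we obtain
$$\partial_AP^\chi_{1,1}=-\frac12\,,\qquad\partial_BP^\chi_{1,1}=\frac1{24}\int_Xc_3-1\,.$$
Since $\partial_BA=-2$, the expression in (i) is killed by both derivations. It lies in $\LL'$ by \eqref{dA}.

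It remains to replace $\LL'$ by $\LL$. An element of $\LL'$ whose expansion lies in $\CC[[q^{1/|G|}]]$ belongs to $\LL$, which proves (i). For (ii), we use induction on $g$ and
$$P_{g,n+1}=\big(\DD+(2g-2)B_1-nA\big)P_{g,n}\,.$$
By (iii) and \eqref{dA}, the terms of $P^\chi_{g,0}$ of positive degree in the $E_k$ have coefficients in $\LL$. The remaining term then has an expansion in $\CC[[q^{1/|G|}]]$. \qed

\section{The conifold point}

\subsection{Overview}
Fix a conifold frame. We apply the embedding $\mathbb F\to\cO'$ of Lemma \ref{periods} to $R$ and $\Theta$ and keep the same notation. So $t$ now means $t_c$, and $\DD t$ is a unit of $\cO$. Equations \eqref{modH}, \eqref{Xrow}, \eqref{int01}, and \eqref{main} remain valid. So do Lemma \ref{vertex}, the dilaton equation, and the vanishing by weight.

By Lemma \ref{poly}, $\Omega^\cW$ and $\nabla$ are holomorphic on the source of $R$,
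$$\cM=\cH\otimes\cO[[z]]\,,\qquad\cM_a=\cH_a\otimes\cO[[z]]\,.$$
We will choose holomorphic edges and tails for which the graph sum \eqref{main} reduces to single vertices.

\subsection{Edges}

\begin{Lemma}\label{hol}
The pair $(\ell_0,\ell_1)$ maps $\cM_a$ onto $\cO[[z]]^2$. The functional $\ell$ maps the kernel $\cM_a'$ onto $\cO[[z]]$.
\end{Lemma}

\begin{proof}
The values of $\ell_0,\ell_1$ on the basis $\nabla^k\sigma_a$ are holomorphic by \eqref{modH} and \eqref{Xrow}. At $z=0$, their values on $\sigma_a,\nabla\sigma_a$ form a triangular matrix with diagonal entries $\Delta_a(0)\omega_0$ and $\Delta_a(0)\omega_0\DD t$. The first claim follows.

Since $R$ is an isometry, $R^{-1}(H^31_a)$ and $R^{-1}(H^21_a)$ are, up to constants, the adjoints of $\ell_0$ and $\ell_1$ for $a^{-1}$. They are therefore holomorphic and span a direct summand $\mathcal I$ of $\cM_a$. The summand is the common kernel of $\ell_0,\ell_1,\ell$, so $\nabla$ preserves $\mathcal I\subset\cM'_a$.

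Let $v$ generate the free rank 1 module $\cM_a'/\mathcal I$, and write $\nabla v=hv$ with $h\in\cO[[z]]$. Since $R$ is invertible, $y=\ell(v)\in\cO'[[z]]$ is nonzero at $z=0$. By Lemma \ref{vertex},
$$z\DD\log y=h-x+1\,.$$
So $\DD\log y$ is holomorphic, and $y$ is a unit of $\cO[[z]]$.
\end{proof}

Split the target $\cH\otimes\cO[[z]]$ as $\cN^-\oplus\cN^0\oplus\cN^+$. Here $\cN^-$ is spanned by all $1_a,H1_a$, and $\cN^+$ by all $H^21_a,H^31_a$. The odd classes and the $o_\gamma$ span $\cN^0$.

\begin{Lemma}\label{edge}
There is a holomorphic edge term $\VV'$ such that every term of
$$\VV''=\VV+(R\otimes R)\VV'$$
has a factor along $\cN^+$ and no factor along $\cN^-$.
\end{Lemma}

\begin{proof}
We construct a parity-preserving isometry $\Phi:\cN^-\oplus\cN^0\oplus\cN^+\to\cM$. On $\cN^+$ and on $\cH'$, let $\Phi=R^{-1}$. By Lemma \ref{hol}, we can choose $\Phi(o_a)\in\cM_a'$ on which $\ell$ equals 1. Then $R\Phi$ is the identity on $\cN^0$ modulo $\cN^+$, so $\Phi$ is isometric on $\cN^0\oplus\cN^+$.

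By the same Lemma, there is a map $\Phi_0:\cN^-\to\Phi(\cN^0)^\perp$ for which the $\cN^-$-component of $R\Phi_0$ is the identity. Define $\Xi:\cN^-\to\cN^+$ by $(u,\Xi v)=(\Phi_0u,\Phi_0v)$, and let $\Phi=\Phi_0-\frac12\Phi\,\Xi$ on $\cN^-$. Then $\Phi$ is an isometry.

Let $\VV'=((\Phi\otimes\Phi)\eta^{-1}-\eta_\cW^{-1})/(z+z')$, so that
$$\VV''=\frac{(R\Phi\otimes R\Phi)\eta^{-1}-\eta^{-1}}{z+z'}\,.$$
The operator $R\Phi-1$ is strictly triangular for the order $\cN^-,\cN^0,\cN^+$. The form $\eta$ pairs $\cN^-$ with $\cN^+$ and $\cN^0$ with itself. The claim follows.
\end{proof}

\subsection{Tails and legs}
Define a local coordinate $\xi=\delta+O(\delta^2)$ by $\frac12\xi^2=x-1-\log x$, and let
$$\Psi_0=\sum_{k\geq0}\frac{(2k-1)!!\,z^k}{\xi^{2k+1}}\,,\qquad
\Psi_1=\frac{\Psi_0-\xi^{-1}}z=\sum_{k\geq0}\frac{(2k+1)!!\,z^k}{\xi^{2k+3}}\,.$$

\begin{Lemma}\label{tail}
For each $a\in K$, there are $v_a,v_a'\in\cM_a$ with
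\begin{gather*}
\ell_0(v_a)=1\,,\qquad\ell(v_a)=t\,\Psi_1\,,\\
\ell_0(v_a')=0\,,\qquad\ell_1(v_a')=1+O(z)\,,\qquad\ell(v_a')=\Psi_0\,.
\end{gather*}
\end{Lemma}

\begin{proof}
The operator $\mathfrak d=(\DD t)^{-1}(z\DD+x-1)$ is a unit times $z\partial_\xi+\xi$. The latter is injective on $\cO'[[z]]$ and sends $\Psi_0$ to 1. Moreover,
$$\cO[[z]]=\CC[[z]]\oplus(z\partial_\xi+\xi)\cO[[z]]\,.$$
So if $\mathfrak dy$ is holomorphic, then $y\in\CC[[z]]\Psi_0+\cO[[z]]$.

Choose $u_0\in\cM_a$ with $(\ell_0,\ell_1)=(1,0)$, and let $u_1=(\DD t)^{-1}\nabla u_0$. By \eqref{int01}, $u_1$ has $(\ell_0,\ell_1)=(0,1)$ and $\nabla u_1\in\cM_a'$. Let $y_k=\ell(u_k)$. Then $\mathfrak dy_0=y_1$, and both $\mathfrak dy_1$ and $\mathfrak d(ty_1-zy_0)=t\,\mathfrak dy_1$ are holomorphic. Modulo $\cO[[z]]$,
$$y_1\equiv\alpha\Psi_0\,,\qquad ty_1-zy_0\equiv\alpha'\Psi_0\,,\qquad\alpha,\alpha'\in\CC[[z]]\,.$$
Since $t/\xi$ is holomorphic, $\alpha'(0)=0$ and $t\Psi_0\equiv zt\Psi_1$. Dividing by $z$, we obtain
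$$y_0\equiv\alpha(0)\,t\Psi_1+h\Psi_0\,,\qquad h\in\cO[[z]]\,.$$

We claim that $\alpha(0)=1$ for every $a$. Modulo $\cM_a'$, we have $\sigma_a=\ell_0(\sigma_a)u_0+\ell_1(\sigma_a)u_1$. Compare the double poles of $\ell$ at $z=0$ using Lemma \ref{vertex}:
$$\Delta_a(0)\,\alpha(0)=\Delta_a^o(0)\,c_\theta(0)\,\mu^{-\theta}\,.$$
The constants are
\begin{gather*}
\Delta_a(0)=\prod_j(-d_j)^{\lceil d_j\theta\rceil-d_j\theta}\,,\qquad
\Delta_a^o(0)=(-1)^{N(\lceil\theta\rceil-\theta)}\,,\\
c_\theta(0)=(-1)^{-N\lceil\theta\rceil}\prod_j(-d_j)^{\lceil d_j\theta\rceil}\,.
\end{gather*}
Since $N=\sum_j d_j$, we find
\begin{equation}\label{norm}
\Delta_a^o(0)\,c_\theta(0)\,\mu^{-\theta}=\Delta_a(0)\,,
\end{equation}
as claimed. Now take $v_a'=\alpha^{-1}u_1$ and $v_a=u_0-hv_a'$, and remove the holomorphic errors in $\ell$ by adding elements of $\cM_a'$.
\end{proof}

\subsection{Proof of Theorem \ref{gap}}
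Form $v_\chi$ and $v'_\chi$ from the $v_a$ and $v'_a$ as $1_\chi$ is formed from the $1_a$. Choose constants $\zeta_\chi\in\CC^*$, and let $v=\sum_\chi\zeta_\chi v_\chi$. For a formal variable $\varepsilon$, the theory
$$\Omega^\varepsilon=\big(\VV',\,\varepsilon z(v-\one)\big)\cdot\Omega^\cW$$
takes values in $\cO[[\varepsilon]]$ on $\cM$. By \eqref{add} and \eqref{main},
$$\Omega^\varepsilon=\Big(\big(\VV'',\,\TT+\varepsilon zR(v-\one)\big)\cdot\Theta\Big)\circ R\,.$$

We evaluate $\Omega^\varepsilon_{g,0}$ and $\Omega^\varepsilon_{1,1}(v'_\chi)$ by the second formula. By Lemmas \ref{edge} and \ref{tail}, every insertion at a vertex on $\cX$ has weight at least 1. Every edge has an end of weight at least 2 at such a vertex. So all graphs with an edge vanish.

Let $g\geq2$, and define
$$m_\chi=(1-\varepsilon)\,\omega_0+\varepsilon\zeta_\chi\,,\qquad
y_\chi(z)=(1-\varepsilon)\,\ell(\one)+\varepsilon\zeta_\chi t\,\Psi_1\,.$$
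On $H^*(X)1_\chi$, only the weight 1 part of the tail contributes. By the dilaton equation, the vertex equals
$$\mathsf c^{\,g-1}\,m_\chi^{2-2g}\,F_g^{\chi,c}\,.$$
The vertex of $\rho\in\Irr(G,\chi)$ is a translated theory of a point. It equals
$$(-1)^{N(g-1)}\Big(\frac{\dim\rho}{|\Gamma|}\,y_\chi(0)\Big)^{2-2g}\int_{\overline M_g}\exp\Big(\sum_{k\geq1}s_k\kappa_k\Big)\,,$$
where $\exp(-\sum s_k\psi^k)=y_\chi(-\psi)/y_\chi(0)$.

Both $m_\chi$ and $\delta^2y_\chi(0)$ lie in $\cO[\varepsilon]$ and take the value $\zeta_\chi$ at $\varepsilon=1$, $x=1$. Multiplying $\Omega^\varepsilon_{g,0}$ by a high power of their product over all $\chi$ gives an element of
$$\cO'[\varepsilon]\cap\cO[[\varepsilon]]=\cO[\varepsilon]\,.$$
Hence the sum of the vertices at $\varepsilon=1$ is holomorphic. The part belonging to $\chi$ is proportional to $\zeta_\chi^{2-2g}$. As the $\zeta_\chi$ are arbitrary, each part is holomorphic.

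At $\varepsilon=1$, we have $y_\chi(0)=\zeta_\chi t\,\xi^{-3}$, and the integral is $\xi^{6-6g}\,\mathsf k_g$. Here $\mathsf k_g$ is the integral attached to the series $\sum_k(2k+1)!!(-\psi)^k$, that is, the integral of the class of Kazarian and Norbury \cite{KN}. The powers of $\xi$ cancel. Using $N\equiv r$ mod 2 and $|\Gamma|=|K||G|$, we obtain
$$F_g^{\chi,c}\equiv-\,\mathsf k_g\,\mathsf d^{\,1-g}\sum_{\rho\in\Irr(G,\chi)}\Big(\frac{\dim\rho}{|G|}\,t\Big)^{2-2g}\mod\cO\,.$$
The number $\mathsf k_g$ depends only on $g$. For the quintic with $G$ trivial, the polar part of the left side is $(-1)^{g-1}5^{1-g}\frac{\BB_{2g}}{2g(2g-2)}\,t^{2-2g}$ by \cite[Theorem 2]{CGYZ}. So $\mathsf k_g=(-1)^g\frac{\BB_{2g}}{2g(2g-2)}$, and the Theorem follows for $g\geq2$.

In genus 1, the same argument applies to $\Omega^\varepsilon_{1,1}(v'_\chi)$ with all $\zeta_\chi=1$. At $\varepsilon=1$, the vertex on $\cX$ gives $dF_1^{\chi,c}/dt$. Each $\rho\in\Irr(G,\chi)$ gives
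$$\frac{\xi^3}t\cdot\frac1\xi\int_{\overline M_{1,1}}\frac{3\kappa_1-\psi_1}{\xi^2}=\frac1{12\,t}\,.$$
Their sum is holomorphic. \qed

\section{Genus one invariants}

\subsection{Growth at infinity}
Let $Y$ be a quintic. We return to the periods $I_0,I_1$. Take $\Gamma$ to be the group of all lifts of $G$ which preserve $\mathsf f$. Then $K$ is the group of fifth roots of unity, and $\Gamma$ acts trivially on $U=\CC$. Call an element of $\mathsf G$ {\em bounded} if its coefficients in $\LL'$ are bounded as $x\to\infty$, and write $\sim$ for equality modulo bounded elements.

\begin{Prop}\label{bounded}
Each $P^\chi_{1,1}$ is bounded.
\end{Prop}

\begin{proof}
Fix $a\in K$. For $a\neq1$, let $\sigma=\sigma_a=1_a$ and $\vartheta=\theta$. For $a=1$, let $\sigma=(\nabla+1)\one$ and $\vartheta=1$. Write $R=R_0+R_1z+\cdots$. Equation \eqref{main} for $(g,n)=(1,1)$ reads
\begin{equation}\label{g1}
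\Omega^\cW_{1,1}(\sigma)=\Theta'_{1,1}(R\sigma)+\tfrac12\str\big(R_0^{-1}R_1\circ\sigma*\big)\,.
\end{equation}

\vspace{4pt}
\noindent$\bullet$ {\em The vertices on $\cX$.} Since $\phi_1(n)=(1+nz)\phi_0(n)$, equation \eqref{Xrow} gives
$$R\sigma|_\cX=\Delta_a\,e^{-\tau'/z}\phi_\vartheta(\nabla^X/z)e_0$$
in all cases. The coefficients are bounded, and $\Delta_a(0)=1$. Two terms contribute: the weight 1 part of $R\sigma$, and its weight 0 part $e_0$ with one tail of weight 2. We have $\Theta_{1,2}(e_0,ze_1)=-\Theta_{1,1}(e_1)$ and $\phi_\vartheta-\phi_0=\vartheta nz+O(z^2)$. The correlators involving only $e_0$ are constant. The contribution is therefore $\sim\vartheta\sum_\chi\chi(a)P^\chi_{1,1}$.

\vspace{4pt}
\noindent$\bullet$ {\em The vertices on $B\Gamma$.} By Lemma \ref{vertex}, the logarithmic $z$-derivative of $\ell(\sigma_a)$ at $z=0$, $w=1$ is
$$\tfrac52\BB_2(\theta)+\big(\tfrac92\theta-\tfrac52\theta^2\big)-\big(2\theta+\tfrac25\big)=\tfrac1{60}\,.$$
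The three terms come from $\Delta_a^o$, $c_\theta$, and $\mathsf g$. With \eqref{norm}, we see that $\delta^2\ell(\one)$ and $x^{-\vartheta}\delta^2\ell(\sigma)$ both have the form
$$1+\big(\tfrac1{60}+O(x^{-1})\big)z+O(z^2)\,.$$
The $\kappa_1$ and $\psi_1$ terms of each vertex cancel up to $O(x^{\vartheta-1})$, so the contribution is bounded.

\vspace{4pt}
\noindent$\bullet$ {\em The left side.} By the dimension count of Lemma \ref{poly}, $\Omega^\cW_{1,1}(\sigma)$ is a constant plus a multiple of $q^\vartheta$. The second term comes from a multiple of $[U]$, whose equivariant integral is $-\frac15$. The multiple can be computed on a fiber $\cW_{\mathsf y}$ with $\mathsf y\neq0$, where the trivial normal bundle contributes the Hodge class $-\lambda_1$. Since $\lambda_1$ is $\frac1{24}$ times the push-forward of $\overline M_{0,3}$,
$$\Omega^\cW_{1,1}(\sigma)\sim\tfrac1{120}\str\big(\sigma*\,\big|\,H^*_{CR}(\cW_{\mathsf y})\big)\,.$$

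Equation \eqref{g1} now becomes
\begin{equation}\label{traces}
\vartheta\sum_\chi\chi(a)P^\chi_{1,1}\sim\tfrac1{120}\str\big(\sigma*\,\big|\,H^*_{CR}(\cW_{\mathsf y})\big)-\tfrac12\str\big(R_0^{-1}R_1\circ\sigma*\big)\,.
\end{equation}
We show that the right side is independent of $G$ up to $\sim$. Restriction from $\cW$ to $\cW_{\mathsf y}$ sets the equivariant parameter to 0 and respects quantum products.

Let $\gamma\notin K$. By the holomorphic Lefschetz formula, $\gamma$ has trace 0 on $H^0(Y,\cO_Y(k))$ for all $k>0$. From the Hilbert series of $Y$, the eigenvalues of $\gamma$ on $V$ are then the five fifth roots of unity. By Proposition \ref{ring}, $R_0^{-1}R_1$ acts on $o_\gamma$ by
$$\frac12\sum_{k=0}^4\BB_2(k/5)=\frac1{60}\,.$$
The fixed locus $W^\gamma$ is an affine line which meets $W_{\mathsf y}$ in a single $K$-orbit. So restriction identifies the sectors $\gamma\notin K$ of $\cW$ and $\cW_{\mathsf y}$. By homogeneity, the two traces of $\sigma*$ on these sectors differ by a constant. Their contributions to \eqref{traces} cancel.

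Consider the sectors of elements of $K$. The untwisted sector of $\cW_{\mathsf y}$ has the cohomology of $W_{\mathsf y}/K=\PP^4$, and the other four have the cohomology of $X$. For both $\cW$ and $\cW_{\mathsf y}$, the even classes and their products do not depend on $G$, and neither does $R$ on $\cH_a$. The odd classes contribute constants: $\sigma*$ moves every sector if $a\neq1$, and acts by the equivariant parameter if $a=1$, by Proposition \ref{ring}.

For trivial $G$, the left side of \eqref{traces} is bounded by Zinger's theorem \cite{Zi},
$$F_1=-\tfrac{31}3\log I_0-\tfrac12\log\DD t-\tfrac{25}{12}\log q-\tfrac1{12}\log\delta\,.$$
So it is bounded for every $G$ and every $a$. Fourier inversion on $K$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{gone}}
Since $\cO_Y(5)$ descends to $X$, all degrees lie in $\frac15\ZZ$. Let $f\in\LL$ be the expression of Theorem \ref{HAE}(i) for $b=1$. It is a rational function of $x^{1/5}=5q^{1/5}$ and is bounded at infinity by Proposition \ref{bounded}. We have
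$$\int_Xc_3=-\frac{200}{|G|}\,,\qquad f|_{q=0}=-\frac1{24}\int_XHc_2=-\frac{25}{12|G|}\,.$$
The series $A$ and $B_1$ become holomorphic in a conifold frame. So Theorem \ref{gap} and Section \ref{const} give all the poles of $f$, and
$$f=-\frac{25}{12|G|}-\frac1{12}\sum_{k=0}^4|\Irr(G,b_0^k)|\ \DD\log\big(1-e^{-2\pi ik/5}x^{1/5}\big)\,.$$

For $G=\ZZ/5$, every $B$-field is trivial, and all five multiplicities are 5. For $G=(\ZZ/5)^2$, the class $H$ is not integral since $\int_XH^3=\frac15$. So $b_0$ generates $H^2(G,\CC^*)=\ZZ/5$, and the multiplicities are $25,1,1,1,1$. Integrating $\DD F_1=P_{1,1}$ yields the two formulas. \qed

\end{document}
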